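\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diff}{diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\isom}{isom}
\DeclareMathOperator{\Out}{Out}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\Gamma}
\newcommand{\rel}{\ \mathrm{rel}\ }
\newcommand{\Or}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}
\title{The Generalized Smale Conjecture for 3-dimensional orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By a theorem of Hatcher \cite{H1}, conjectured by Smale, the diffeomorphism group of the 3-sphere deformation retracts to $\Or(4)$. The \emph{Generalized Smale Conjecture} predicts the same relation between diffeomorphisms and isometries for other geometric spaces. McCullough and Rubinstein \cite{MR}, extending work of Ivanov \cite{I2}, proved it for the binary dihedral spaces and for the lens spaces $L(4n,2n-1)$, $n\geq2$.

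For closed manifolds the conjecture has since been settled. The inclusion $\Isom(M)\to\Diff(M)$ is a homotopy equivalence for all spherical $M$ \cite{HKMR,BK1,BK2} and all hyperbolic $M$ \cite{G}. In five further geometries it is a homotopy equivalence on identity components \cite{H2,I1,MSo,BK3}. In the last geometry, $S^2\times\R$, even this is false \cite{H3}.

The natural setting for the conjecture is that of orbifolds. For orientable spherical orbifolds, the path components were determined by Cuccagna and Zimmermann \cite{CZ} and by Mecchia and Seppi \cite{MeSe}, and the full conjecture was proved by Chow and Li \cite{CL}. For aspherical orbifolds with singular points, the earlier work that we know concerns path components: see Zimmermann \cite{Z1,Z2} and, for the related manifolds with two-sided projective planes, Kalliongis and McCullough \cite{KM}.

In this paper we prove the conjecture for every closed geometric 3-orbifold, orientable or not, whose geometry is not $S^2\times\R$. The six aspherical geometries are covered by one statement, which needs no geometric hypothesis: \emph{the diffeomorphisms of $\R^3$ that commute with a proper cocompact action of a discrete group form a contractible group.} There are three kinds of singular orbifolds to consider.

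\begin{enumerate}
\item[I.] Those with rotation axes. We drill out the axes, as in \cite{CZ}.
\item[II.] Those without axes that can be cut along a mirror or a two-sided incompressible surface. They may contain cones on the projective plane, to which the theorem of Hatcher and Ivanov \cite{H2,I1} does not apply. We extend that theorem.
\item[III.] The hyperbolic orbifolds whose only singularities are such cones. We use the partially defined hyperbolic metrics of Bamler and Kleiner \cite{BK1}, and make their filling argument equivariant.
\end{enumerate}

Cases II and III rest on the Smale Conjecture for the cone on the projective plane. We prove it by intersecting surfaces with levels close to a one-sided surface, an idea taken from \cite{I2,MR}. Chow and Li state their spherical result for subgroups of $\SO(4)$, but their deformation theorem allows reflections and may well yield the nonorientable spherical cases too. We therefore claim no priority for those cases. We prove them because the aspherical theorem depends on them.

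As an application we answer, for smooth actions on aspherical manifolds, a question of Lucas \cite{L} on higher Birman--Hilden properties.

\section{Notation and statement of results}\label{results}

Maps and actions are smooth, actions are effective, and mapping spaces have the $C^\infty$ topology. We write $\diff$ and $\isom$ for identity components. Our diffeomorphism groups have the homotopy type of CW-complexes \cite{P}, so it suffices to prove weak equivalences. We use the equivariant isotopy extension and tubular neighborhood theorems without comment. In particular, restriction maps are fibrations over unions of path components, and fixing a submanifold and its normal derivative is equivalent to fixing a neighborhood of it. Corners are rounded.

Let $W=X/\G$ be a compact orbifold, with $X$ a simply connected manifold. Then $\Diff(W)$ is the normalizer of $\G$ in $\Diff(X)$, divided by $\G$. The centralizer is denoted by $\Diff^\G(X)$, and
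$$K(W)=\Diff^\G(X\rel\partial X)$$
is its subgroup of elements that are the identity near $\partial X$. If $W$ is an aspherical manifold with nonempty boundary, $K(W)$ is the group of diffeomorphisms of $W$ homotopic to the identity relative to the boundary. Closed orbifolds are allowed to have mirrors.

\begin{theorem}\label{aspherical}
Let $\G$ act properly discontinuously and cocompactly on $\R^3$, and let $\OO=\R^3/\G$. Then $\Diff^\G(\R^3)$ is contractible. Consequently $\pi_0(\Diff(\OO))\to\Out(\G)$ is injective, $\pi_1(\Diff(\OO))$ is the center of $\G$, and $\pi_k(\Diff(\OO))=0$ for $k\geq2$.
\end{theorem}

\begin{theorem}\label{smale}
Let $\OO$ be a closed connected geometric 3-orbifold, not necessarily orientable.
\begin{enumerate}
\item[(a)] If its geometry is $S^3$ or $\HH^3$, then $\Isom(\OO)\to\Diff(\OO)$ is a homotopy equivalence.
\item[(b)] If its geometry is $\mathbb E^3$, $\mathrm{Nil}$, $\mathrm{Sol}$, $\HH^2\times\R$ or $\widetilde{\mathrm{SL}}_2$, then $\isom(\OO)\to\diff(\OO)$ is a homotopy equivalence.
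\end{enumerate}
\end{theorem}

The 3-torus shows that (b) must be restricted to identity components, and $S^2\times S^1$ shows that the eighth geometry must be omitted \cite{H3}.

\begin{corollary}\label{BH}
Let a finite group $G$ act on a closed aspherical 3-manifold $M$. The group of equivariant diffeomorphisms injects on $\pi_k$ into $\Diff(M)$ for all $k\geq1$, and also for $k=0$ if $\pi_1(M)$ has trivial center.
\end{corollary}

Besides the standard theory of 3-manifolds and 3-orbifolds \cite{Hem,J,BMP}, including geometrization, we use the following results.

\begin{enumerate}
\item[(A)] $K(W)$ is contractible when $W$ is
\begin{itemize}
\item a compact $P^2$-irreducible 3-manifold with nonempty boundary \cite{W,He,H2,I1,H1};
\item a closed aspherical 3-manifold (the same references, with \cite{Sc,BO,GMT,G,MSo,BK3});
\item a compact 2-orbifold without mirrors whose universal cover is contractible \cite{Sm,Gr,BH,MH}.
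\end{itemize}
Also $\Diff(S^2)\simeq\Or(3)$ and $\Diff(\R P^2)\simeq\SO(3)$ \cite{Sm,Gr}.

\item[(B)] For finite $G\subset\SO(4)$, the inclusion $\Isom(S^3/G)\to\Diff(S^3/G)$ is a homotopy equivalence \cite{CL,MeSe}.

\item[(C)] A finite group action on $S^3$ or on a closed hyperbolic 3-manifold is conjugate to an isometric action \cite{DL}. By doubling, a finite action on $D^3$ is conjugate to a linear one.

\item[(D)] (\cite[\S\S1 and 6]{BK1}) Let $(M,g_M)$ be a closed orientable hyperbolic 3-manifold. Singular Ricci flow assigns to each Riemannian metric $g$ on $M$ an open set $W_g\subset M$ and a metric $\check g$ on $W_g$, with these properties.
\begin{itemize}
\item $(W_g,\check g)$ is isometric to the complement of a finite set in $(M,g_M)$. It equals $(M,g)$ when $g$ is hyperbolic.
\item If $g_j\to g$, then each compact subset of $W_g$ eventually lies in $W_{g_j}$, and $\check g_j\to\check g$ smoothly on it.
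\item The assignment is natural under all diffeomorphisms of $M$. This is the uniqueness of singular Ricci flow.
\end{itemize}
\end{enumerate}

Section~\ref{isometry} records what we need about isometries. Section~\ref{mainthms} reduces the theorems above to Theorem~\ref{main}, which covers Case~II. That theorem is proved in the last two sections.

\section{Calculation of isometry groups}\label{isometry}

Let $X$ be one of the six aspherical geometries, let $\G\subset\Isom(X)$ be discrete and cocompact, and let $Z$ be its centralizer in $\Isom(X)$. Elements of $Z$ have bounded displacement. The isometries of bounded displacement form a vector group on which $\G$ acts linearly, and $Z$ is the fixed subspace. Thus $Z$ is contractible, and $\isom(\OO)=Z/(Z\cap\G)$ is as follows.

\begin{center}
\begin{tabular}{|l|l|l|}\hline
geometry & bounded displacement & $\isom(\OO)$\\ \hline
$\HH^3$, Sol & the identity & trivial\\
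$\mathbb E^3$ & translations & $(S^1)^r$, $0\leq r\leq3$\\
Nil, $\HH^2\times\R$, $\widetilde{\mathrm{SL}}_2$ & fiber translations & $S^1$ or trivial\\ \hline
\end{tabular}
\end{center}

For any action, $\G^+$ denotes the orientation-preserving subgroup. An \emph{axis} is a nonempty fixed set of a nontrivial element of $\G^+$. If there are no axes, each singular point lies on a mirror or has local group $\{\pm I\}$. We call points of the second kind \emph{inversion points}.

\begin{lemma}\label{linear}
Let $G\subset\Or(4)$ be finite, with $G\neq G^+$. If $G$ has an axis in $S^3$, the identity component of the centralizer of $G^+$ in $\Or(4)$ is a torus. Otherwise $G$ is $\langle r\rangle$, $\langle -r\rangle$ or $\langle r,-r\rangle$ for a reflection $r$.
\end{lemma}

\begin{proof}
The centralizer of a rotation with an axis lies in $\Or(2)\times\Or(2)$. Suppose there are no axes. An element of $G-G^+$ has $1$ and $-1$ among its eigenvalues, so its square fixes a plane and is trivial. It is therefore a reflection up to sign. Each $g\in G^+$ is then $\pm rr'$ for reflections $r,r'$. So $g^2$ fixes a plane, $g^2=I$, and $g=\pm I$.
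\end{proof}

\section{Homotopy type of the space of diffeomorphisms}\label{mainthms}

Call $W=X/\G$ \emph{admissible} if $\G^+$ acts freely and $N=X/\G^+$ is a compact, irreducible, aspherical 3-manifold. Thus $W$ is $N$, or the quotient of $N$ by an orientation-reversing involution $\tau$.

\begin{theorem}\label{main}
Let $W$ be admissible. Then $K(W)$ is contractible in each of these cases:
\begin{enumerate}
\item[(i)] $\partial W\neq\emptyset$;
\item[(ii)] $W$ has a mirror;
\item[(iii)] $W$ has an inversion point, and $\G$ acts on a tree with no global fixed point.
\end{enumerate}
\end{theorem}

The proof occupies sections~\ref{generic} and~\ref{parameterization}. From the present section it uses only the next two lemmas.

A surface $S\subset W$ is \emph{essential} if it is compact, connected, properly imbedded, two-sided, aspherical, disjoint from the singular set, and $\pi_1(S)\to\G$ is injective. It may be parallel to the boundary.

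\begin{lemma}\label{cut}
Let $W=X/\G$ be a compact 3-orbifold with $X$ contractible, having a singular point or a boundary point. Let $S$ be a union of disjoint essential surfaces, cutting $W$ into pieces $W_i$. The stabilizer of $S$ in $K(W)$ is weakly equivalent to $\prod K(W_i)$.
\end{lemma}

\begin{proof}
An element $f$ of the stabilizer acts on the tree dual to the preimage of $S$, commuting with $\G$. It fixes each vertex whose region meets $\partial X$. It also fixes each vertex whose region contains a singular point: edge stabilizers are torsion-free, so a nontrivial element fixing that point fixes exactly one vertex.

The fixed set of $f$ is thus a nonempty $\G$-invariant subtree. If it were proper, then by cocompactness there would be a vertex farthest from it, and this vertex would be a leaf. The corresponding piece would be a compact aspherical manifold whose whole boundary is a component of $S$ carrying its fundamental group. This is impossible, since the boundary is null-homologous mod~2.

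So $f$ preserves each lifted surface and its two sides. Restriction is a fibration from the stabilizer to the product of the groups $K(S_j)$, for the components $S_j$ of $S$. The base is contractible by (A), and the fiber is equivalent to $\prod K(W_i)$.
\end{proof}

\begin{lemma}\label{surfaces}
Let $Y$ be a $P^2$-irreducible 3-manifold that is not closed, and $S\subset Y$ an essential surface. The space of surfaces isotopic to $S$ relative to $\partial S$ is weakly contractible.
\end{lemma}

\begin{proof}
A compact subset of $Y$ lies in a compact $P^2$-irreducible submanifold, obtained by filling in balls in a regular neighborhood. So we may take $Y$ compact and connected, with $\partial Y\neq\emptyset$. Then $K(Y)$ acts transitively on the space. By (A) and Lemma~\ref{cut}, both $K(Y)$ and the stabilizer are weakly contractible.
\end{proof}

From here to the end of this section we assume Theorem~\ref{main}.

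\subsection{Rotation axes}\label{axes}

Let $\G$ act properly and cocompactly on $X=\R^3$, or be a finite subgroup of $\Or(4)$ acting on $X=S^3$. Suppose that the union $A$ of the axes is nonempty. In $\R^3$ each axis is a properly imbedded line, by Smith theory. In $S^3$ the axes are great circles, and any two meet or link. In both cases $X-A$ is irreducible.

Remove an invariant open regular neighborhood of $A$ and divide by $\G^+$. The result is a compact, irreducible, aspherical manifold $N$ with nonempty boundary. If $\G\neq\G^+$, the generator $\tau$ of $\G/\G^+$ acts on $N$, and $N/\tau$ is admissible. It also acts by conjugation on $D=\Diff^{\G^+}(X)$, with $D^\tau=\Diff^\G(X)$.

Let $V\subset A$ be the set of \emph{vertices}, the points whose stabilizer in $\G^+$ is not cyclic. Let $D_1$ and $D_2$ consist of the elements of $D$ that are the identity near $V$ and near $A$, respectively. Taking derivatives gives homotopy fiber sequences
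\begin{equation}\label{sequences}
D_1\to D\to J_1,\qquad D_2\to D_1\to J_2 .
\end{equation}
Here $J_1$ is the group of $\G^+$-equivariant bundle automorphisms of $TX|_V$. The group $J_2$ consists of the $\G^+$-equivariant automorphisms of the normal bundle of $A-V$ that are the identity near $V$. Both are allowed to move the base. The $\tau$-fixed subgroups also form homotopy fiber sequences. We describe the identity components, using a $\G$-invariant metric.

\emph{The group $J_1$.} A noncyclic finite subgroup of $\SO(3)$ has finite centralizer in $\Or(3)$. So the identity component consists of positive symmetric maps. It is convex, hence $\tau$-equivariantly contractible.

\emph{The group $J_2$.} An element of the identity component is described on each component of $A-V$ by three invariant functions. They are its displacement along the axis, and the rotation angle and positive part of its normal derivative relative to parallel transport. Deform the positive part linearly to the identity. Deform the other two functions linearly to zero on components that end at vertices, and to their mean values on the remaining components.

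This is a $\tau$-equivariant deformation retraction onto a group $\R^m/L$, with $L$ discrete and $\tau$ acting linearly. When $X=\R^3$, the displacement is a well-defined real number, so a loop in $J_2$ is trivial if its rotation number about every axis is zero.

\emph{The group $D_2$.} Its identity component is equivalent to $K(N)$, and the $\tau$-fixed subgroup of $K(N)$ is $K(N/\tau)$. Both are contractible, by (A) and Theorem~\ref{main}(i).

For a space $H$ with an involution $\tau$, let $H^{h\tau}$ be the space of homotopy fixed points, that is, of equivariant maps $S^\infty\to H$. We need one elementary fact.
\begin{itemize}
\item[($*$)] If $H$ is a disjoint union of spaces $\R^m/L$ and $\tau$ is affine, then $H^\tau\to H^{h\tau}$ is a weak equivalence.
\end{itemize}
Indeed, over an invariant component, both spaces have one component for each $L$-conjugacy class of lifts of $\tau$ to an involution of $\R^m$, and each of these is a $K(L^\tau,1)$. For $H^\tau$ this holds because an affine involution has a nonempty affine fixed set.

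\begin{lemma}\label{tame}
If $\G\neq\G^+$, then $D^\tau\to D^{h\tau}$ is injective on $\pi_0$ and bijective on $\pi_k$ for $k\geq1$.
\end{lemma}

\begin{proof}
For a group $H$ with involution, let $\Phi(H)$ be the homotopy fiber of $H^\tau\to H^{h\tau}$ over the identity. It depends only on the identity component of $H$. The descriptions above and ($*$) show that $\Phi(J_1)$, $\Phi(J_2)$ and $\Phi(D_2)$ are weakly contractible. Applying $\Phi$ to \eqref{sequences} gives homotopy fiber sequences, so $\Phi(D)$ is weakly contractible. Since $D^\tau\to D^{h\tau}$ is a homomorphism, the lemma follows.
\end{proof}

\subsection{Spherical orbifolds}

\begin{proposition}\label{spherical}
For every finite $G\subset\Or(4)$, the inclusion $\Isom(S^3/G)\to\Diff(S^3/G)$ is a homotopy equivalence. For every finite $H\subset\Or(3)$, the group $\Diff^H(D^3\rel\partial D^3)$ is contractible.
\end{proposition}

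\begin{proof}
Write $Z(G)$ for the centralizer in $\Or(4)$. We first show that
\begin{equation}\label{central}
Z(G)\to\Diff^G(S^3)\quad\text{is a homotopy equivalence.}
\end{equation}
For $G=G^+$ this follows from (B), by passing to normalizers and then to the kernels of their maps to $\mathrm{Aut}(G)$.

Let $H\subset\Or(3)$ act on $S^3$ fixing a pole $p$. The derivative at $p$ maps $\Diff^H(S^3)$ to the space of equivariant isomorphisms $T_pS^3\to T_xS^3$, where $x$ ranges over the fixed points of $H$. The fiber is equivalent to $\Diff^H(D^3\rel\partial D^3)$. The group $Z(H)$ maps homeomorphically to the subspace of isometries, which is a deformation retract. So \eqref{central} for $H$ is equivalent to the second assertion of the proposition for $H$.

Now let $G\neq G^+$. Suppose $G$ has an axis, and consider
$$Z(G)=Z(G^+)^\tau\longrightarrow D^\tau\longrightarrow D^{h\tau}\simeq Z(G^+)^{h\tau}.$$
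The composite is an equivalence by Lemma~\ref{linear} and ($*$). By Lemma~\ref{tame} the second map is then an equivalence, and hence so is the first.

If $G$ has no axis, it is one of the three groups of Lemma~\ref{linear}, and $Z(G)=\Or(1)\times\Or(3)$. For $G=\langle-r\rangle$ apply the equivalence above with $H=\{\pm I\}$, and Theorem~\ref{main}(i). If $r\in G$, restrict to the fixed sphere of $r$ and record the action on its two sides. This gives a fibration over $\Or(1)\times\Diff^H(S^2)\simeq Z(G)$, where $H$ is trivial or $\{\pm I\}$. Its fiber $\Diff^H(D^3\rel\partial D^3)$ is contractible. This proves \eqref{central}, and with it the second assertion.

It remains to see that an automorphism $\alpha$ of $G$ induced by a diffeomorphism is induced by an element of $\Or(4)$. By (B), $\alpha$ preserves traces on $G^+$. An element $g\in G-G^+$ has fixed points in $S^3$, and its derivative at each has trace $\mathrm{tr}(g)-1$. So $\alpha$ preserves these traces too. Orthogonal representations with the same character are orthogonally conjugate.
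\end{proof}

\subsection{Hyperbolic orbifolds}

\begin{proposition}\label{hyperbolic}
If $\G\subset\Isom(\HH^3)$ is discrete and cocompact, then $\Diff^\G(\HH^3)$ is contractible.
\end{proposition}

\begin{proof}
Choose a torsion-free normal subgroup $\Lambda\subset\G^+$ of finite index in $\G$, and put $M=\HH^3/\Lambda$ and $G=\G/\Lambda$. The centralizer of $\Lambda$ in $\G$ is trivial. So $\Diff^\G(\HH^3)$ is the group of $G$-equivariant diffeomorphisms of $M$ that are homotopic to the identity.

\emph{Step 1: partially defined diffeomorphisms.} Given a metric $g$, use (D) to choose an isometry $e$ from $(M-S,g_M)$ onto $(W_g,\check g)$, with $S$ finite. Let $B$ be a union of disjoint balls containing $S$ in its interior. Each sphere of $e(\partial B)$ bounds a ball in $M$. These balls do not contain $e(M-B)$, since a punctured copy of $M$ cannot be imbedded in $S^3$. So they are the complementary regions of $e(M-B)$, and $e$ induces an outer automorphism of $\pi_1(M)$.

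By Mostow rigidity, there is exactly one choice of $(S,e)$ for which this outer automorphism is trivial. Call it $(S_g,e_g)$. If $g$ is $G$-invariant, then by uniqueness and naturality $S_g$ is invariant and $e_g$ is equivariant.

Suppose $g_j\to g$, and let $C$ be the complement of small open balls about $S_g$. For large $j$ the imbeddings $e_{g_j}^{-1}e_g\colon C\to M$ are defined and induce the identity on $\pi_1$. They pull $g_M$ back to metrics converging smoothly to $g_M$. Every subsequence therefore has a further subsequence converging smoothly to a local isometry. This limit lifts to the restriction of an isometry of $\HH^3$ commuting with $\Lambda$, so it is the inclusion. Hence the set of pairs $(g,x)$ with $x\in S_g$ is closed, and $e_g$ varies continuously in the $C^\infty$ topology off this set.

\emph{Step 2: filling.} Let $g_t$ be invariant metrics parameterized by a compact polyhedron $L$, and write $S_t$, $e_t$ for the associated data. We claim that for every open neighborhood $U\subset L\times M$ of $\{(t,x):x\in S_t\}$ there is a continuous family of equivariant diffeomorphisms $\phi_t$ of $M$ with $\phi_t(x)=e_t(x)$ for $(t,x)\notin U$.

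We induct on $k=\dim L$. Triangulate $L$ so finely that each $k$-simplex $\sigma$ has an invariant union $B_\sigma$ of disjoint round balls, possibly empty, with
$$\sigma\times B_\sigma\subset U,\qquad S_t\subset\mathrm{int}\,B_\sigma\quad(t\in\sigma).$$
Apply the inductive hypothesis to the $(k-1)$-skeleton and the open set
$$\{(t,x)\in U: x\in\mathrm{int}\,B_\sigma\text{ for every $k$-simplex }\sigma\ni t\}.$$

For $t\in\sigma$, consider the space of equivariant diffeomorphisms that agree with $e_t$ outside $B_\sigma$. It is nonempty. Indeed, the stabilizers act linearly on the complementary balls of $e_t(M-B_\sigma)$, by (C). An equivariant diffeomorphism between linear actions on $S^2$ is equivariantly isotopic to an orthogonal map, by uniformization, so it extends over the balls. The space is then contractible by Proposition~\ref{spherical}. These spaces form a bundle over $\sigma$, so the family already chosen on $\partial\sigma$ extends. This proves the claim.

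\emph{Step 3.} Let $f_t$, $t\in S^k$, be a family in our group, where $k\geq0$. Extend the metrics $g_t=(f_t)_*g_M$ over $D^{k+1}$, using the convexity of the space of invariant metrics. For $t\in S^k$ we have $S_t=\emptyset$ and $e_t=f_t$. Step~2, with $U=\mathrm{int}\,D^{k+1}\times M$, extends $f_t$ over $D^{k+1}$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{aspherical}, assuming Theorem~\ref{main}]
The kernel of $\Diff(\OO)\to\Out(\G)$ is the quotient of $\Diff^\G(\R^3)$ by the center of $\G$. So only the first assertion needs proof.

\medskip\noindent\emph{Orbifolds without axes.} Here $\OO$ is admissible. If it is a manifold, apply (A). If it has a mirror, apply Theorem~\ref{main}(ii). If $N=\R^3/\G^+$ is hyperbolic, apply (C) and Proposition~\ref{hyperbolic}. Otherwise $\OO$ has an inversion point, and we verify the hypothesis of Theorem~\ref{main}(iii).

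If $N$ is not geometric, $\G$ acts on the canonical tree of its torus decomposition. In the remaining cases we find a torsion-free normal subgroup $\Lambda$ of finite index in $\G$ and a $\G$-invariant line in $H^1(\Lambda;\Q)$. Integrating an eigenform representing this line gives an action of $\G$ on $\R$ with discrete unbounded orbits.
\begin{itemize}
\item For Sol, take a torus bundle group. Its first Betti number is~1.
\item For $\mathbb E^3$, take $\Lambda=\Z^3$. An inversion has a unique fixed point, so it commutes with no nontrivial element of $\Lambda$ and acts as $-I$. The holonomy of $N$ is cyclic or $(\Z/2)^2$, and it preserves a rational line.
\item Otherwise $N$ is Seifert fibered over a hyperbolic base, or is a Nil manifold. It has an orientation-reversing diffeomorphism, so its Euler number is zero and we may take $\Lambda=\pi_1(F)\times\Z$ with $F$ a hyperbolic surface. The center spans an invariant line in $H_1(\Lambda;\Q)$. The annihilator of an invariant complement is the required line.
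\end{itemize}

\medskip\noindent\emph{Orbifolds with axes: higher homotopy groups.} We use the notation of section~\ref{axes}. By Lemma~\ref{tame} it suffices to show that $D$ is contractible, so assume $\G=\G^+$. The group $\G$ is one-ended, and a group acting properly on a line is virtually cyclic. So every axis has an infinite orbit.

By \eqref{sequences}, for $k\geq1$ the group $\pi_k(D)$ is a quotient of $\pi_k(D_1)$, which injects into $\pi_k(J_2)$. It remains to show that a loop $f_t$ in $D_1$ has rotation number zero about each axis $\ell$.

For $x\notin\ell$, the class of the loop $f_t(x)$ in $H_1(\R^3-\ell)=\Z$ is independent of $x$. Taking $x$ near $\ell$ shows that it is the rotation number. Fix a regular point $x$ and a compact set $C$ in which $f_t(x)$ is contractible. Only finitely many axes meet $C$, so some translate $\gamma C$ misses $\ell$. The loop $f_t(\gamma x)$ is contractible in $\gamma C$, and the rotation number is zero.

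\medskip\noindent\emph{Orbifolds with axes: connectedness.} This part follows the method of \cite{CZ}; compare \cite{Z1,Z2}. Let $P\subset\partial N$ consist of the tori around singular circles and the annuli around singular edges. The rest of $\partial N$ consists of pairs of pants around vertices.

A diffeomorphism of $\OO$ can be isotoped to preserve $(N,P)$ and the decomposition of the complement into tubes and balls. Isotopies of $(N,P)$ extend over the tubes and balls, and the extension of a diffeomorphism is unique up to isotopy. For edges and vertices the uniqueness follows from (A) and Proposition~\ref{spherical}. For a singular circle, make the map linear near the circle; what remains is a twist of a collar, undone by rotating the solid torus.

By Alexander's theorem and (C), a sphere in $\OO$ with two cone points bounds a ball whose singular set is one unknotted arc. This has two consequences.

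First, an incompressible torus $T\subset N$ that is not boundary-parallel is essential in $\OO$. Otherwise the equivariant loop theorem gives a compressing disk with one cone point. Compressing yields a sphere with two cone points. So $T$ bounds a solid torus that is nonsingular or has the singular set as its core, a contradiction.

Second, consider a proper incompressible annulus in $N$ with one boundary circle a meridian. The other circle has finite order in $\G$, so it is a meridian too. Capping both off gives a sphere with two cone points, and the annulus is parallel into $P$. Note that every essential simple curve in one of the pairs of pants is a meridian.

Take the canonical torus decomposition of $N$. It cuts $N$ into Seifert fibered or atoroidal pieces $N_i$, and cuts $\OO$ into pieces $\OO_i=X_i/\G_i$. Any $f\in D$ can be deformed to preserve the tori. By Lemma~\ref{cut} it suffices to show that each $K(\OO_i)$ is connected, and by (A) we may assume that $\OO_i$ is singular. Since $K(T)$ is contractible for each boundary torus $T$, our equivariant isotopies of $X_i$ need not fix the boundary pointwise. The group $\G_i$ equals $\G$ or contains $\Z^2$, so it is not virtually cyclic. In particular it preserves no finite set of axes and has no nontrivial finite normal subgroup. Let $f\in K(\OO_i)$.

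Suppose $N_i$ is Seifert fibered. The fiber is not a meridian, since that would generate a finite normal subgroup of $\G_i$. So the fibering extends over $\OO_i$, and $X_i$ is fibered by lines over the contractible universal cover of the base orbifold. Since $\G_i$ is not virtually cyclic, $N_i$ is not a solid torus or an $I$-bundle over the torus or Klein bottle. Its fibering is therefore unique up to isotopy \cite[Chapter~VI]{J}, and we may assume that $f$ is fiber-preserving. The induced map of the base cover is equivariant and preserves each boundary line. By (A) it is equivariantly isotopic to the identity. Lifting this isotopy, we may assume that $f$ preserves each line. It commutes with a translation of each line, so linear interpolation deforms it to the identity.

Suppose $N_i$ is not Seifert fibered. It is not the product of a pair of pants with an interval, since $\OO$ is not spherical. The statement about annuli shows that $N_i$ is acylindrical relative to $P$ and the decomposing tori. By Thurston's theorem it is hyperbolic, with cusps along these and with geodesic boundary along the pairs of pants. By Mostow--Prasad rigidity and Waldhausen's theorem, $f$ is isotopic on $N_i$ to an isometry. This extends over the tubes and balls to a diffeomorphism of $\OO_i$ of finite order. So $f$ is joined to a map $h$ that commutes with $\G_i$ and has a power in the center of $\G_i$.

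That center is trivial. Otherwise the Seifert fiber space theorem and \cite{MS} (see also \cite{BMP}) would give a circle action on $\OO_i$, and hence on $N_i$. Thus $h$ has finite order. If $h\neq1$, its axis is $\G_i$-invariant, which is impossible. So $h=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smale}]
The spherical case is Proposition~\ref{spherical}. In the other cases, $\isom(\OO)\to\diff(\OO)$ is the quotient of $Z\to\Diff^\G(X)$ by the center of $\G$. Both groups are contractible, by section~\ref{isometry} and Theorem~\ref{aspherical}. In the hyperbolic case $\Isom(\OO)\cong\Out(\G)$ by Mostow rigidity, so the inclusion is also bijective on path components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{BH}]
The universal cover of $M$ is $\R^3$. Let $\G$ be the group of lifts of elements of $G$, and let $\Lambda=\pi_1(M)$. The identity component of the equivariant diffeomorphism group is the quotient of the contractible group $\Diff^\G(\R^3)$ by its intersection with $\Lambda$. This intersection lies in the center of $\Lambda$, which is $\pi_1(\Diff(M))$. That proves the cases $k\geq1$. If $\Lambda$ is centerless, an equivariant diffeomorphism homotopic to the identity has a unique lift commuting with $\Lambda$. By uniqueness this lift lies in the connected group $\Diff^\G(\R^3)$.
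\end{proof}

\section{Generic position configurations}\label{generic}

We begin the proof of Theorem~\ref{main} with the cone on the projective plane.

\begin{theorem}\label{cone}
The group $\Diff^{\{\pm I\}}(D^3\rel\partial D^3)$ is contractible.
\end{theorem}

Let $\F$ be the space of smooth 2-spheres $F\subset\R^3$ with $F=-F$. Such a sphere misses the origin, since a smooth involution of $S^2$ cannot have exactly one fixed point. It encloses the origin, by Brouwer's theorem. We will show that $\F$ is weakly contractible.

Put $h(x)=x_3/|x|$. For $0<u<1$ the level $A_u=h^{-1}(u)$ is an open annulus, a union of rays, and is disjoint from $-A_u$. As $u\to0$ these levels approach the plane $\Pi=\{x_3=0\}$, which is one-sided in the quotient.

\begin{lemma}\label{circles}
Let $F\in\F$ be semialgebraic. For all small $u>0$, $F$ is transverse to $A_u$, and exactly one circle of $F\cap A_u$ is essential in $A_u$.
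\end{lemma}

\begin{proof}
Choose $\epsilon$ so that $h|_F$ has no critical value in $(0,\epsilon]$, and let $\Omega=h^{-1}((0,\epsilon])$. Each component of $F\cap\Omega$ is a half-open annulus meeting every level in one circle. The number of essential circles is odd, because $F$ encloses the origin. Suppose it is at least three. Then there are components $C_1,C_2,C_3$ made of essential circles such that $C_2$ separates $C_1$ from $C_3$ in $\Omega$.

The vertical projection of $C_i\cap A_u$ to $\Pi$ is a simple closed curve around the origin. It meets its negative, since the two curves enclose equal areas. Letting $u\to0$, we find $y_i\in\Pi$ such that both $y_i$ and $-y_i$ lie in the closure of $C_i$. By the curve selection lemma there is a path from $y_i$ to $-y_i$ with interior in $C_i$. It projects to an essential loop in the projective plane $F/{\pm I}$.

Any two such loops meet. Since $C_1$ is disjoint from $\pm C_3$, this forces $y_1=\pm y_3$. Thus a point $y\in\Pi$ lies in the closures of both $C_1$ and $C_3$.

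If $F$ is transverse to $\Pi$ at $y$, then $F\cap\Omega$ is connected near $y$, a contradiction. Otherwise $F$ is near $y$ the graph of a function $\varphi$ on a small disk $\Delta\subset\Pi$. For suitably small $\eta$ and $\Delta$, the set
$$\{(z,s): z\in\Delta,\ \max(0,\varphi(z))<s<\eta\}$$
is connected, lies in $\Omega-F$, and has points of both $C_1$ and $C_3$ in its closure. This contradicts the choice of $C_2$.
\end{proof}

Identify $(\R^3-0)/{\pm I}$ with $\R P^2\times\R$. For $p\in\R P^2$, let $\F_p\subset\F$ be the open set of spheres whose quotient meets $\{p\}\times\R$ in exactly one point, transversely.

\begin{lemma}\label{rays}
Every intersection $\F_{p_1}\cap\dots\cap\F_{p_n}$, $n\geq1$, is weakly contractible. Hence so is every union $\F_{p_1}\cup\dots\cup\F_{p_n}$.
\end{lemma}

\begin{proof}
The members of a compact family in the intersection are graphs over a union $\Delta$ of small disks about the $p_j$. After a vertical isotopy they meet $\Delta\times\R$ in $\Delta\times\{0\}$. What remains of each is a two-sided surface $F'$ in the $P^2$-irreducible manifold $R\times\R$, where $R=\R P^2-\mathrm{int}\,\Delta$. It is diffeomorphic to $R$ and has boundary $\partial R\times\{0\}$.

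The projection $F'\to R$ is a diffeomorphism over a collar of $\partial R$, so it is surjective on $\pi_1$. Free groups of finite rank are Hopfian, so it is bijective on $\pi_1$. It is therefore homotopic to a diffeomorphism relative to the boundary. By \cite[Corollary~5.5]{W} and \cite{He}, $F'$ is isotopic to $R\times\{0\}$ relative to the boundary. Lemma~\ref{surfaces} now contracts the family. The statement about unions is the nerve theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cone}]
Let $F_t$, $t\in S^k$, be a family in $\F$, where $k\geq0$. Write $F_t$ as the regular zero set of an even function depending continuously on $t$. Approximate these functions in $C^1$, on a large ball, by a continuous family of even polynomials. This deforms the family so that every $F_t$ is semialgebraic.

By Lemma~\ref{circles}, for each $t$ there are a level $A_u$ and a compactly supported isotopy of $A_u$ that carries a ray to a line meeting $F_t$ once, transversely. The same isotopy works for nearby $t$ and, transported to them, on nearby levels. So finitely many such isotopies, on \emph{distinct} levels $A_{u_1},\dots,A_{u_n}$, serve for all $t$.

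Extend them to odd isotopies of $\R^3$ with disjoint compact supports. The inverse of their product moves the whole family into a union $\F_{p_1}\cup\dots\cup\F_{p_n}$. By Lemma~\ref{rays} the family is null-homotopic. So $\F$ is weakly contractible.

The space of odd imbeddings $D^3\to\R^3$ deformation retracts to $\Or(3)$, by rescaling and polar decomposition. It fibers over the connected space $\F$ with fiber $\Diff^{\{\pm I\}}(D^3)$. Hence $\Or(3)\to\Diff^{\{\pm I\}}(D^3)$ is a weak equivalence. By (A), so is $\Or(3)\to\Diff^{\{\pm I\}}(S^2)$. The fiber of restriction to the boundary is therefore contractible.
\end{proof}

\section{Parameterization}\label{parameterization}

Until the final proof, $W=N/\tau=X/\G$ is admissible, has no mirrors, and has at least one inversion point. The complement of the inversion points has fundamental group $\G$. It is irreducible, since a sphere in it lifts to two spheres that bound disjoint balls in $N$. Our aim is to confine families of surfaces to $P^2$-irreducible open subsets of $W$, where Lemma~\ref{surfaces} applies.

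For an open set $U\subset W$ missing the inversion points, define its \emph{hull} $\widehat U$ by deleting from $W$ those components of $W-U$ that contain inversion points. The hull is open, and $U\subset U'$ implies $\widehat U\subset\widehat{U'}$. The deleted sets are connected, so:
\begin{itemize}
\item[($**$)] A compact region without inversion points, whose frontier lies in $\widehat U$, is contained in $\widehat U$.
\end{itemize}

\begin{lemma}\label{hull}
Let $U=U_1\cup U_2$, where each $U_i$ is open and connected and the image of $\pi_1(U_i)$ in $\G$ is torsion-free. Then $\widehat U$ is $P^2$-irreducible.
\end{lemma}

\begin{proof}
Irreducibility follows from ($**$). A two-sided projective plane in $\widehat U$ would lift to a $\tau$-invariant sphere in $N$. This sphere bounds a unique ball, which is invariant and contains exactly one fixed point. Let $B\subset W$ be its image and $p$ its inversion point.

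The component of $W-U$ containing $p$ lies in the interior of $B$. It therefore has a compact neighborhood in $B$ bounded by a closed surface $\Sigma\subset U$. In $B-p$, the surface $\Sigma$ is homologous mod~2 to the link of $p$, a projective plane. So the orientation class $w\in H^1(B-p;\Z/2)$ satisfies $w^2[\Sigma]\neq0$.

A loop in $U_i\cap B$ has order at most~2 in $\G$ and lies in a torsion-free subgroup, so it is trivial in $\G$. Thus $w$ vanishes on each of the open sets $\Sigma\cap U_i$. They cover $\Sigma$, so $w^2|_\Sigma=0$, a contradiction.
\end{proof}

\begin{lemma}\label{isotopy}
Let $S$ be essential and let $F=f(S)$ with $f\in K(W)$. If $U\supset F\cup S$, then $F$ is isotopic to $S$ in $\widehat U$, relative to $\partial S$.
\end{lemma}

\begin{proof}
Make $F$ transverse to $S$, keeping $\partial F=\partial S$. Each move below pushes $F$ across a region without inversion points that is bounded by pieces of $F$ and $S$. By ($**$), all the moves take place in $\widehat U$.

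First remove inessential circles of intersection, using balls. This settles the case of a disk, so assume that $S$ is not one.

Let $F^+$ and $S^+$ be the preimages in $N$. Since $f$ is equivariant and $X$ is contractible, a component of $F^+$ is homotopic to a component of $S^+$ relative to the boundary. By \cite[Proposition~5.4]{W} there is a product region $Q\subset N$, pinched along its corners, with one face in $F^+$ and the other in $S^+$. Choose $Q$ minimal. A piece of $F^+$ or $S^+$ inside $Q$ would be incompressible, with its boundary in one face. By \cite[Proposition~3.1]{W} it would cut off a smaller product region. So the interior of $Q$ misses $F^+\cup S^+$.

The faces of $Q$ are connected and $F$ and $S$ are two-sided in $W$. So $Q$ and $\tau Q$ lie on the same side of $F$ along their $F$-faces, and on the same side of $S$ along their $S$-faces. If they meet, they coincide near a common point and are equal.

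If they are disjoint, $Q$ projects to a product region in $W$. If they are equal, $\tau$ acts freely on each face $R$, and $\pi_1(R/\tau)$ maps isomorphically to the orbifold fundamental group of $Q/\tau$. This group is torsion-free, so $\tau$ acts freely on $Q$. Then $Q/\tau$ is a product by Stallings' theorem \cite[Chapter~10]{Hem}.

In either case, pushing $F$ across the image of $Q$ reduces the number of interior intersection circles or carries $F$ onto $S$. Repeating this proves the lemma.
\end{proof}

\begin{proposition}\label{split}
If an essential surface $S$ cuts $W$ into pieces $W_i$, then $K(W)$ is weakly equivalent to $\prod K(W_i)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{cut} it suffices to show that the orbit $K(W)\cdot S$ in the space of surfaces is weakly contractible. Let $F_t$, $t\in S^k$, be a family in it, where $k\geq0$.

Choose $\delta>0$ so that the $(2k+2)\delta$-neighborhood of each $F_t$ lies in a tubular neighborhood missing the inversion points. Triangulate $S^k$ so that surfaces over a common simplex have Hausdorff distance less than $\delta$. For a $d$-simplex $\sigma$ with barycenter $b$, let $U_\sigma$ be the union of a fixed open tubular neighborhood of $S$ and the $(2d+2)\delta$-neighborhood of $F_b$. Then $U_\sigma$ contains $F_t$ for all $t\in\sigma$, and it contains $U_{\sigma'}$ for each face $\sigma'$ of $\sigma$.

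Let $E_\sigma$ be the space of surfaces isotopic to $S$ in $\widehat{U_\sigma}$, relative to $\partial S$. By Lemmas~\ref{hull} and~\ref{surfaces}, it is weakly contractible. By Lemma~\ref{isotopy}, it contains $F_t$ for all $t\in\sigma$. Also $E_{\sigma'}\subset E_\sigma$ for each face $\sigma'$. By induction over the skeleta, we obtain a homotopy from $F_t$ to the constant family $S$ that stays in $E_\sigma$ over each $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
An admissible orbifold without singular points is $P^2$-irreducible and is covered by (A). Cutting an admissible orbifold along essential surfaces or mirrors gives admissible pieces.

\emph{Mirrors.} By Smith theory the fixed surface of a reflection in $X$ is contractible, so it is the universal cover of a mirror $F$. An element of $K(W)$ preserves it and restricts to an element of $K(F)$. It preserves the orientations of both $X$ and the fixed surface, hence also the two sides. By (A), restriction to the mirrors is a fibration with contractible base. Its fiber is equivalent to the product of the groups $K(W_i)$, for the pieces obtained by cutting along the mirrors. These pieces have boundary and no mirrors. So we may assume that the singular set is a nonempty set of inversion points.

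\emph{Case (i).} Let $m(N)$ be the largest number of disjoint, pairwise nonparallel, closed incompressible surfaces of positive genus in the interior of $N$, counting boundary-parallel ones. It is finite by Haken's theorem. Let $c(N)$ be the sum of the squares of the genera of the components of $\partial N$. We induct on $(m(N),c(N))$, ordered lexicographically.

If $\partial N$ contains a sphere, $N$ is a ball, and we apply (C) and Theorem~\ref{cone}. Otherwise we find an essential surface $S$ with nonempty boundary such that every component $N_i$ of $N$ cut along the preimage $S^+$ has smaller complexity. Proposition~\ref{split} then completes the induction.

For any such $S$ we have $m(N_i)\leq m(N)$. Indeed, closed incompressible surfaces in $N_i$ remain incompressible in $N$. A product region between two of them misses $S^+$, because each component of $S^+$ reaches $\partial N$.

If $\partial N$ is compressible, the loop theorem, applied in the complement of the inversion points, gives a compressing disk $S$ for $\partial W$. Cutting along $S^+$ lowers $c$.

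Suppose that $\partial N$ is incompressible. The restriction $H^1(N;\Q)\to H^1(\partial N;\Q)$ is nonzero, so some integral class $\alpha$ with $\tau^*\alpha=\pm\alpha$ restricts nontrivially. Represent it by a map $N\to S^1$ that is equivariant for an isometric action of $\tau$ on $S^1$. The preimage of the orbit of a generic point is dual to $\alpha$ or $2\alpha$. It projects to a two-sided surface in $W$ missing the inversion points.

Compress this surface in $W$ until each component is $\pi_1$-injective. The homology class of its preimage does not change. So some component $S$ has a lift $S_1$ whose boundary is nonzero in $H_1(\partial N)$. Then $S$ is essential, and $S_1$ is not boundary-parallel.

Let $T$ be a component of $\partial N$ meeting $S_1$. No closed surface in the interior of $N_i$ is parallel to $T$ in $N$. Otherwise $S_1$ would lie in a product $T\times I$ with its boundary in $T$, and would be boundary-parallel by \cite[Proposition~3.1]{W}. So a copy of $T$ can be added to any family counted by $m(N_i)$, and $m(N_i)<m(N)$.

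\emph{Case (iii).} We may assume that $W$ is closed and, after subdividing, that $\G$ inverts no edge of the tree. Choose an equivariant map from $X$ to the tree. The preimage of generic points of the edges gives a two-sided surface in $W$ missing the inversion points. By the usual compressions, realized by homotopies of the map, we make each component $\pi_1$-injective. The group of each complementary region fixes a vertex.

Spheres among the components bound balls, and projective planes bound quotients of balls. If there were no other components, one complementary region would carry all of $\G$, and $\G$ would fix a vertex. So there is an essential surface. Proposition~\ref{split} and case (i) complete the proof.
\end{proof}

\end{document}
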